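\documentclass{elsart}
\usepackage{amsmath,amssymb}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\epsilon}

\begin{document}
\begin{frontmatter}
\title{Pulled fronts to all orders: relaxation, curvature and an
interface equation with memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We address three connected questions about ``pulled'' fronts in the
equation $\partial_t\phi=\nabla^2\phi+g(\phi)$, for a smooth
nonlinearity of KPP type, any dimension $d$, and steep initial
conditions without any symmetry. {\em (i)} We prove that the front
profile is slaved, to every order in $1/t$, to the motion of one of its
level surfaces. {\em (ii)} We show that this surface obeys, again to
every order, an effective interface equation with a memory in time.
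{\em (iii)} From this equation we obtain a complete asymptotic
expansion of the front position in powers of $t^{-1/2}$ and $\ln t$,
with coefficients that are smooth functions of the direction. For $d=1$
this proves the expansion predicted by Graham, and we sum its leading
logarithms. For $d\ge2$ it gives the corrections which vanish at long
times, starting with the universal terms
$-(d+2)\sqrt{\pi/t}+\frac{d+2}{8}[4d+11-6(d+2)\ln2]\,t^{-1}\ln t$.
\end{abstract}
\end{frontmatter}

\section*{Introduction}

A front which is pulled into an unstable state by its leading edge
approaches its final speed very slowly. The standard example is
\begin{equation}\label{pde}
 \partial_t\phi=\nabla^2\phi+g(\phi)~,\qquad g'(0)=1~,
\end{equation}
whose fronts have the asymptotic speed $v^*=2$. In his lecture notes
\cite{vs}, van Saarloos reported, from work with Ebert \cite{evs}, that
in one dimension the point where $\phi=h$ moves with the velocity
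\begin{equation}\label{old}
 v_h=2-\frac{3}{2t}\Big(1-\sqrt{\frac{\pi}{t}}\,\Big)+\cdots~.
\end{equation}
He argued that this rules out the usual effective interface
approximation for curved fronts (see also \cite{evs2}), and he left
open whether a description with memory could take its place.

The leading correction in (\ref{old}) goes back to Bramson
\cite{bramson}. The next one, a term $-3\sqrt{\pi/t}$ in the position,
was proved for $g=\phi-\phi^2$ by Nolen, Roquejoffre and Ryzhik
\cite{nrr}. Berestycki, Brunet and Derrida \cite{bbd1,bbd2} then found
a universal $t^{-1}\ln t$ term. Graham \cite{graham} proved it, for the
same $g$ and compact perturbations of a step, with a remainder
$O(t^{-3/2+\delta})$. He also predicted the form of all further terms.
To our knowledge this prediction has remained unproved, and a recent
application \cite{spezzano} has to take the next terms as a hypothesis.
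Whether such expansions may be differentiated, as (\ref{old}) requires,
is a separate question, raised in \cite{bb}. Less is known for $d\ge2$.
G\"artner \cite{gartner} and Ducrot \cite{ducrot} located the front at
the radius $2t-\frac{d+2}{2}\ln t+O(1)$. Roquejoffre, Rossi and
Roussier-Michon \cite{rrr} showed, for $g=\phi-\phi^2$, that the
bounded term converges to a Lipschitz function of the direction. We
know of no result on the terms beyond it.

Here we obtain all terms, in every dimension. We take $g$ smooth on
$[0,1]$ and of the type considered in \cite{kpp},
\begin{equation}\label{kpp}
 g(0)=g(1)=0~,\quad g>0\ \mbox{on }(0,1)~,\quad g'\le g'(0)=1~,\quad
 g'(1)<0~.
\end{equation}
We write $x=r\omega$ with $|\omega|=1$, and $\nabla_S$, $\Delta_S$ for
the gradient and Laplacian on the unit sphere. For $d=1$ we put $r=x$,
$\omega=1$ and omit angular derivatives, so that step-like data are
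included. The initial condition is measurable, nonzero and steep:
\begin{equation}\label{steep}
 0\le\phi(0,x)\le\min(1,Ce^{-\Lambda r})\qquad\mbox{for some }\Lambda>1~.
\end{equation}
A level $0<h<1$ is fixed throughout, and $\delta>0$ is arbitrarily
small.

Our {\em first theme} is that {\em at long times the level $\phi=h$ is
a smooth surface $r=R(t,\omega)=2t+X(t,\omega)$, and the profile around
it is determined, to any order in $1/t$, by the local derivatives of
$R$.} The precise statement is Eq.~(\ref{slave}). The interior of a
pulled front can thus be eliminated adiabatically.

The leading edge can be eliminated too, but it leaves a memory behind.
This is our {\em second theme: for every $J\ge1$ the surface obeys
\begin{equation}\label{memory}
 \sum_{j=0}^{2J-1}\partial_t^{j/2}H_j=
 \sum_{i=0}^{J-1}b_i(\omega)\,t^{-3/2-i}+O(t^{-J-1+\delta})~,\quad
 \partial_t^{1/2}f=\partial_t\!\int_0^t\!\frac{f(s)\,ds}{\sqrt{\pi(t-s)}}~.
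\end{equation}
Here $H_j=R^{(d-1)/2}e^X[(-X)^j/j!+O(t^{-1+\delta})]$ is a local
expression in $R$ and its derivatives, whose form depends on $J$ but not
on the initial condition.} The $H_j$ are switched on smoothly at some
large time, and the smooth functions $b_i$ record what happened before.

Solving (\ref{memory}) leads to the {\em third theme}, which is our
main result: {\em the front position has a complete asymptotic expansion
\begin{equation}\label{main}
 R(t,\omega)\sim2t+\sum_{n\ge0}t^{-n/2}P_n(\ln t,\omega)~,
\end{equation}
uniform in $\omega$, which may be differentiated any number of times in
$t$ and $\omega$. Each $P_n$ is a polynomial in $\ln t$ with $C^\infty$
coefficients, of degree at most $n/2$ if $n\ge1$. The initial condition
enters only through the constant terms $a_j(\omega)$ of the $P_{2j}$.
All else follows from the recursion (\ref{rec}), which starts with
\begin{align}
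 P_0&=-\tfrac{d+2}{2}\ln t+a_0~,\qquad P_1=-(d+2)\sqrt\pi~,\label{P01}\\
 P_2&=\mu_d\ln t+a_1~,\qquad
 \mu_d=\tfrac{d+2}{8}\,[\,4d+11-6(d+2)\ln2\,]~,\label{P2}\\
 P_3&=\tfrac13P_1\Big[P_2+\tfrac14\big((d-1)P_0+\Delta_SP_0
 +|\nabla_SP_0|^2\big)\Big]+C_3~,\label{P3}
\end{align}
where $C_3$ depends only on $g$, $h$ and $d$. For $n\ge1$ the
coefficient of $(\ln t)^{\lfloor n/2\rfloor}$ in $P_n$ depends only on
$n$ and $d$. For $d=1$ these leading logarithms are those of
\begin{equation}\label{LL}
 -\tfrac32\ln\tau-3\sqrt{\pi/\tau}~,\qquad \tau=t-\tfrac23\mu_1\ln t~.
\end{equation}}

Several ideas below are borrowed. The slaving of the front interior is
the picture of \cite{evs}. The Laplace identity of section \ref{s2},
and the idea of finding the position by cancelling its singularities,
are due to Brunet and Derrida \cite{bd} and to \cite{bbd1,bbd2}, where
the first terms for $d=1$ were obtained without error estimates for
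(\ref{pde}). For rigorous work with such an identity in a free boundary
model, see \cite{bpt}. Our barrier is in the spirit of \cite{hnrr}, and
commuting vector fields are a familiar tool for wave equations
\cite{klainerman}. What we add are bounds on derivatives of all orders,
the extension to curved fronts, and an inversion argument which turns
the identity into a proof.

\section{The front region --- smoothness and slaving}\label{s1}

\subsection{The starting point \cite{gartner,ducrot}}

Let us introduce
\[
 \sigma=\frac{d-1}{2}~,\quad \nu=\frac{d+2}{2}~,\quad
 y=r-2t+\nu\ln t~,\quad N(\phi)=\phi-g(\phi)~.
\]
By (\ref{kpp}), $N'\ge0$ and $N=\phi^2\tilde N(\phi)$ with $\tilde N$
smooth. The only result on the long time behavior that we take over is
the lower bound of \cite{gartner,ducrot} (for $d=1$, see
\cite{bramson,hnrr}): {\em for every $h'<1$ there is an $L$ such that
\begin{equation}\label{lower}
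 \phi\ge h'\qquad\mbox{for }r\ge0~,\ y\le-L~,\ t\mbox{ large}~.
\end{equation}}
This is known for compactly supported data, and extends to (\ref{steep})
by comparison. We also use the classical front $U(\xi)$, the unique
solution of $U''+2U'+g(U)=0$ with $U(-\infty)=1$, $U(0)=h$ and
$U(\infty)=0$. It has $U'<0$, and it decays with all its derivatives as
$O(\xi e^{-\xi})$.

Comparison with plane waves of the linearized equation gives
\begin{equation}\label{crude}
 \phi\le\min\big(1,Ce^{(1+\lambda^2)t-\lambda r}\big)~,\qquad
 \lambda=1\mbox{ or }\Lambda~.
\end{equation}
By interior parabolic estimates, every derivative of $\phi$ in $t$ and
$x$ obeys the same bound for $t\ge1$, up to a constant factor.

We need a way to say that a function varies slowly. Let $\Omega$ be any
of the rotation generators $x_a\partial_b-x_b\partial_a$, and $\Omega^i$
any product of $i$ of them, so that $\Delta_S=\sum\Omega^2$. We write
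$f(t,\omega)\in S^{-\alpha}$ if, uniformly in $\omega$,
\[
 (t\partial_t)^j\Omega^if=O(t^{-\alpha+\delta})\qquad
 \mbox{for all }i,j\ge0\mbox{ and all }\delta>0~.
\]
Note that $\ln t\in S^0$. For profiles we use the space $\cE$ of smooth
functions of $\xi\in\mathbb R$ for which the norms
$\|\partial_\xi^mf\|_\lambda=\sup e^{\lambda\xi}|\partial_\xi^mf|$ are
finite for all $m$ and all $0<\lambda<1$. It contains $U$, and is closed
under products and under multiplication by $\xi$ or by smooth functions
of $U$. The class $S^{-\alpha}(\cE)$ is defined as above, in each of
these norms.

The following {\em interpolation rule} will be used several times:
{\em if $f\in S^0$ and $f=O(t^{-\alpha+\delta})$ for all $\delta$, then
$f\in S^{-\alpha}$.} It follows from
$\|f\|_{C^m}\le C\|f\|_{C^0}^{1-m/n}\|f\|_{C^n}^{m/n}$ on unit balls in
the variables $(\ln t,\omega)$, with $n$ large. Applied to
$e^{\lambda\xi}f$, the argument also works for $S^0(\cE)$.

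\subsection{A barrier for the linearized equation}

We first divide out the decay of the leading edge. With
$E=(r/2t)^\sigma e^y$, the field $\psi=E\phi$, viewed as a function of
$(t,y,\omega)$, obeys
\begin{equation}\label{psi}
 (\partial_t-\partial_y^2)\psi=-\frac\nu t\partial_y\psi+\frac3{2t}\psi
 +\frac{\Delta_S-\sigma(\sigma-1)}{r^2}\,\psi-EN(\psi/E)~.
\end{equation}
We work at large $t$ in the region $y\ge-\sqrt t$, where $r\ge t$. The
linearization of (\ref{psi}) is governed by
\[
 \cP=\partial_t-\partial_y^2+\frac\nu t\partial_y-\frac3{2t}
 -\frac{\Delta_S-\sigma(\sigma-1)}{r^2}+N'(\phi)~.
\]
The term $3/2t$ causes growth, while $N'(\phi)$ acts as an absorbing
wall behind the front. The following barrier shows that the net growth
is slower than any power of $t$.

Fix $0<\delta<1$, put $\theta=1-\delta/3$, and define $K>0$ by
$\theta(1-\theta)K^2=6$. Since $N'(1)>1$, we can use (\ref{lower}) to
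choose $L$ such that $N'(\phi)\ge1$ for $y\le-L$. With $s=y+L$ and
$\eta=y/\sqrt t$, let
\[
 W_\delta=t^\delta\rho(y)\,e^{-q(\eta)}~,\qquad
 \rho=\begin{cases}e^{\theta s}&s\le0~,\\
 1+\theta(1+s/2-e^{-s/2})&s\ge0~,\end{cases}
\]
where $q=0$ for $\eta\le0$ and $q'=\frac\theta2\min(\eta,K)$ for
$\eta\ge0$. This function is $C^1$ and piecewise smooth, which suffices
for the maximum principle. Differentiating, and dropping the positive
term $\nu\rho'/(t\rho)$, we find
\begin{align*}
 \frac{\cP W_\delta}{W_\delta}&\ge
 \Big(N'(\phi)-\frac{\rho''}{\rho}\Big)
 +\frac1t\Big(\delta-\frac32+Q\Big)-\frac{C}{t^{3/2}}~,\\
 Q&=q'\Big(\frac\eta2-q'\Big)+q''+2\sqrt t\,q'\,\frac{\rho'}{\rho}\ \ge0~.
\end{align*}
The first bracket is at least $1-\theta^2$ for $s<0$, and at least
$\theta e^{-s/2}/(4\rho)$ for $s>0$. It is therefore at least
$c\,e^{-2y_+/3}$, with $y_+=\max(y,0)$. For $\eta>K$ we have
$Q\ge\theta(1-\theta)K^2/4=3/2$. For $0<\eta<K$ we have
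$Q\ge\theta(\frac12+y\rho'/\rho)$, and $y\rho'/\rho\to1$ as
$y\to\infty$. So the second bracket exceeds $\delta/3$ beyond some fixed
$y=L_1$. For $y\le L_1$ the first bracket dominates when $t$ is large.
Together this gives
\begin{equation}\label{barrier}
 \cP W_\delta\ge c\,\big(e^{-2y_+/3}+t^{-1}\big)\,W_\delta~.
\end{equation}
For $y>-L$ we only used $N'\ge0$, so there (\ref{barrier}) also holds
for $\cP-N'(\phi)$.

\subsection{All derivatives vary slowly}

Let $Z=2t\partial_t+y\partial_y$ be the generator of diffusive scaling.
We claim that {\em for every $D=Z^j\partial_y^m\Omega^i$ and every
$0<\delta<1$,
\begin{equation}\label{claim}
 |D\psi|\le CW_\delta\qquad\mbox{for }y\ge-\sqrt t~,\quad
 t\ge t_1(D,\delta)~.
\end{equation}}

The boundary of this region causes no trouble. The operator $D$ is a
combination of ordinary derivatives with polynomially bounded
coefficients. Hence $|D\psi|\le Ct^Ce^y\le CW_\delta$ on $y=-\sqrt t$.
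On bounded time intervals $D\psi=O(y^Ce^{-(\Lambda-1)y})$ as
$y\to\infty$, by (\ref{crude}), whereas
$W_\delta\ge c\,e^{-Ky/(2\sqrt t)}$ for $y\ge0$. If $t_1$ is large,
$D\psi/W_\delta$ is thus bounded at $t=t_1$ and vanishes as
$y\to\infty$.

For $D=1$ we have $\psi\le Ce^y\le CW_\delta$ when $y\le-L$. For $y>-L$
we have $(\cP-N')\psi\le0$, and the maximum principle gives
(\ref{claim}).

For the other $D$ we use induction on $(j,m,i)$ in lexicographic order,
proving the claim for all $\delta$ at each step. Apply
$(Z+2)^j\partial_y^m\Omega^i$ to (\ref{psi}), and use
\[
 (Z+2)(\partial_t-\partial_y^2)=(\partial_t-\partial_y^2)Z~,\quad
 (Z+2)\,t^{-1}=t^{-1}Z~,\quad Z\partial_y=\partial_y(Z-1)~.
\]
The terms in which all derivatives fall on a single $\psi$ combine into
$\cP D\psi$, and we are left with $\cP D\psi=F_1+F_2$.

Here $F_1$ comes from the linear terms. All $Z$- and $y$-derivatives of
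$r^{-2}$ are $O(t^{-2})$, so $F_1$ is a sum of terms $O(1/t)\,D'\psi$.
Each $D'$ has fewer factors $Z$ than $D$, or the same number and fewer
factors $\partial_y$. It thus precedes $D$, even if it contains two more
$\Omega$'s. Hence $|F_1|\le CW_\delta/t$.

The part $F_2$ comes from the nonlinear term
$E^{-1}\psi^2\tilde N(\psi/E)$. Derivatives of $E^{-1}$ are bounded by
$C(1+|y|)^CE^{-1}$. Each term of $F_2$ is therefore bounded by
$C(1+|y|)^CE$ times a product of at least two, and at most some number
$p$, of factors $|E^{-1}D'\psi|$, with $D'$ preceding $D$. By the
induction hypothesis with a smaller $\delta'$, each factor is at most
$Ct^{\delta'}e^{\delta'|y|-y_+}$. It follows that
\[
 |F_2|\le Ct^{p\delta'}e^{-[1-(p+1)\delta']\,|y|}
 \le Ce^{-2y_+/3}\,W_\delta
\]
if $(p+1)\delta'\le\delta/6$ and $t\ge9K^2$. By (\ref{barrier}), a large
multiple of $W_\delta$ is a barrier for $\pm D\psi$, and (\ref{claim})
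follows.

Since $2t\partial_t=Z-y\partial_y$, we conclude that for all $\delta>0$
and $0<\lambda<1$,
\begin{equation}\label{conormal}
 |(t\partial_t)^j\partial_y^m\Omega^i\phi|\le Ct^\delta e^{-\lambda y}
 \qquad(y\ge-\sqrt t\,)~,
\end{equation}
with the time derivative taken at fixed $y$.

\subsection{The profile follows the interface}

By (\ref{pde}) and (\ref{conormal}),
$\partial_y^2\phi+2\partial_y\phi+g(\phi)\to0$ uniformly on every half
line $y\ge\mbox{const}$. Take any sequence of points with $t\to\infty$
and $r\ge0$ at which $\phi$ tends to a value in $(0,1)$. By
(\ref{lower}), $y$ stays bounded below. Along a subsequence, the radial
profiles around these points converge in $C^2_{\rm loc}$ to a
nonconstant solution of $V''+2V'+g(V)=0$ with values in $[0,1]$. This is
the equation of a damped particle in a potential, so $V$ runs from $1$
to $0$ and is a translate of $U$.

Consequently, at large $t$ we have $\partial_y\phi\le-c<0$ wherever
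$\phi$ lies in a given compact part of $(0,1)$, and every ray crosses
each such level exactly once. Let $y=Y(t,\omega)$ be the crossing of the
level $h$, so that $X=Y-\nu\ln t$. From (\ref{lower}) and
(\ref{conormal}) we get $-L\le Y\le\delta\ln t+C_\delta$, with $L$
enlarged if necessary. Implicit differentiation of $\phi=h$ then gives
\begin{equation}\label{Y}
 X,\ Y,\ e^{Y}\in S^0~,\qquad Y\ge-L~.
\end{equation}

We now put $\xi=r-R(t,\omega)$ and
$f=\chi(\xi/\sqrt t)\,(\phi-U(\xi))$, where $\chi$ is a smooth step from
$0$ on $(-\infty,-\frac12]$ to $1$ on $[-\frac14,\infty)$. Then
$f\in S^0(\cE)$ and $f=0$ at $\xi=0$. Also $\sup|f|\to0$, by the local
convergence and the single crossing of levels. For $\xi\ge-\sqrt t/4$,
Eq.~(\ref{pde}) reads, with $\cL=\partial_\xi^2+2\partial_\xi+g'(U)$,
\begin{align}
 \cL f={}&-\big[g(U+f)-g(U)-g'(U)f\big]+\partial_tf
 -\Big(\partial_tX+\frac{d-1}{R+\xi}\Big)\partial_\xi(U+f)\nonumber\\
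 &-\frac1{(R+\xi)^2}\sum\big(\Omega-(\Omega X)\partial_\xi\big)^2(U+f)~.
 \label{inner}
\end{align}
If we expand the coefficients in $\xi/R$ to high enough order,
(\ref{inner}) holds for all real $\xi$ up to an error in $S^{-J}(\cE)$,
for any given $J$. Indeed, on $\xi\le-\sqrt t/4$ every element of
$S^0(\cE)$ is smaller than any power of $t$ in each norm, as one sees by
lowering $\lambda$. The interpolation rule takes care of the derivatives
of the error.

The key point is that {\em $\cL f=F$ has a unique solution with $f(0)=0$
and $\|f\|_\lambda\le C\|F\|_\lambda$, for each $0<\lambda<1$, without a
solvability condition}. To see this, consider the equation for
$e^{\lambda\xi}f$. At $-\infty$ its characteristic exponents
$\lambda-1\pm\sqrt{1-g'(1)}$ have opposite signs. There is thus an
exponential dichotomy on the left half line \cite{coppel}, and a bounded
solution there, unique up to a multiple of $e^{\lambda\xi}U'$. At
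$+\infty$ both exponents equal $\lambda-1<0$, so every continuation
stays bounded. The condition $f(0)=0$ fixes the multiple, because
$U'(0)\ne0$. Derivatives are controlled by the equation, so $\cL^{-1}$
is continuous on $\cE$.

Applying this to (\ref{inner}) gives
$\|f\|_\lambda\le C\sup|f|\,\|f\|_\lambda+O(t^{-1+\delta})$. Hence
$f\in S^{-1}(\cE)$ by interpolation.

To go further, let us call a {\em monomial} any product $M$ of factors
$1/R$ and $\partial_t^j\Omega^iX$ with $i+j\ge1$. Its {\em weight} is
the number of factors $1/R$ plus the number of time derivatives. A
monomial of weight $w$ lies in $S^{-w}$, and $\partial_t$ raises the
weight. On the right of (\ref{inner}), $f$ occurs either at least
quadratically, or together with $\partial_t$, $\partial_tX$ or $1/R$.
So if $f$ is known modulo $S^{-J}(\cE)$, Taylor expansion gives the
right hand side modulo $S^{-J-1}(\cE)$, and $\cL^{-1}$ returns $f$ to
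that accuracy. By iteration, for every $J$,
\begin{equation}\label{slave}
 f-\sum_{1\le{\rm weight}(M)<J}M\,U_M(\xi)\ \in\ S^{-J}(\cE)~.
\end{equation}
The sum is finite, and the $U_M\in\cE$ depend only on $g$, $h$ and $d$.
Its part of weight one is $[\partial_tX+(d-1)/R]\,U_1$, with
$U_1=-\cL^{-1}U'$. This establishes our first theme.

\section{An effective interface equation with memory}\label{s2}

Equation (\ref{slave}) says nothing about how the interface moves. That
information resides in the leading edge, and we extract it with a
Laplace transform.

\subsection{From long times to small $\ep$ and back}

For a function $f(t,\omega)$, switched on smoothly at some positive
time, let
\[
 \hat f(\ep,\omega)=\int_0^\infty e^{-\ep^2t}f(t,\omega)\,dt~,\qquad
 |\arg\ep|\le\pi/4~.
\]
A different switch changes $\hat f$ by an entire function of $\ep^2$.
All estimates below are for $\ep\to0$ in this closed sector, and all
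polynomials have coefficients that are smooth in $\omega$. We need three
facts.

{\em (a) For an integer $n\ge0$ and a polynomial $p$, the transform of
$t^{-(n+3)/2}p(\ln t)$ is $\ep^{n+1}\tilde p(-2\ln\ep)$ plus an entire
function of $\ep^2$. The polynomial $\tilde p(\ell)$ satisfies
\begin{equation}\label{gamma}
 \partial_\ell\,\tilde p=\Gamma(1+\partial_\ell)\,\gamma_n(\partial_\ell)\,p~,
 \qquad \gamma_n(s)=\frac{\Gamma(s-\frac{n+1}2)}{\Gamma(s)}~.
\end{equation}
Modulo entire functions of $\ep^2$, every $\tilde p$ arises in this way.}

Functions of $\partial_\ell$ act on polynomials through their Taylor
series. For large ${\rm Re}\,s$ and ${\rm Re}\,\ep^2>0$, the integral of
$e^{-\ep^2t}t^{s-(n+3)/2}$ over $t>0$ is
$\ep^{n+1}e^{s\ell}\,\Gamma(s-\frac{n+1}2)$, with $\ell=-2\ln\ep$. The
piece removed by the switch is entire in $\ep^2$ and continues
meromorphically in $s$. Comparing Laurent coefficients at $s=0$ gives
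(\ref{gamma}). For odd $n$, $\gamma_n(0)\ne0$, and $\ep^{n+1}$ is itself
a power of $\ep^2$. For even $n$, $\gamma_n$ has a simple zero at $0$,
and $\tilde p=\Gamma(\partial_\ell-\frac{n+1}2)\,p$ is an invertible
relation which preserves the degree. This proves the last statement.

{\em (b) If $f\in S^{-\alpha}$ with $\alpha>1$, then $\hat f$ is a
polynomial in $\ep^2$ plus $O(|\ep|^{2\alpha-2-\delta})$, for all
$\delta>0$.}

Indeed, for ${\rm Re}\,z\ge0$ and $i<a\le i+1$, the Taylor polynomial of
degree $i$ approximates $e^{-z}$ within $C|z|^a$. Take $z=\ep^2t$ and
$a$ just below $\alpha-1$.

{\em (c) Conversely, if $f\in S^{-3/2}$ and $\hat f$ has the form in
(b), then $f\in S^{-\alpha}$.}

To prove this, take a Schwartz function $\zeta$ whose Fourier transform
$\tilde\zeta$ has compact support and equals $1$ near the origin. Put
$\zeta_T(s)=\zeta(s/T)/T$ with $T=t^{1-\delta}$, and extend $f$ by zero
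to negative times. All moments of $\zeta$ but the zeroth vanish, and
$\partial_t^nf=O(t^{-n})$. Taylor's formula therefore gives
$f(t)-(\zeta_T*f)(t)=O((T/t)^n)$ for every $n$. On the other hand,
\[
 (\zeta_T*f)(t)=\frac1{2\pi}\int e^{{\rm i}\tau t}\,\tilde\zeta(T\tau)\,
 \hat f(\sqrt{{\rm i}\tau}\,)\,d\tau~.
\]
The polynomial part of $\hat f$ produces derivatives of $\zeta_T$ at the
point $t$, which are smaller than any power of $t$. The rest contributes
$O(T^{-\alpha+\delta})$. Since $\delta$ is arbitrary, the interpolation
rule gives $f\in S^{-\alpha}$.

\subsection{Eliminating the leading edge}

Let $k=1-\ep$, with $|\ep|\le\ep_0<\min(\Lambda-1,1/(8\nu))$, and define
\[
 H(t,\omega,\ep)=\int N(\phi(t,x))\,e^{k(\omega\cdot x-2t)}\,dx~.
\]
As $N$ is quadratic for small $\phi$, only the front region matters in
this integral. This is what allows us to express $H$ in terms of the
interface.

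The region $y\le-\sqrt t/8$ contributes less than any power of $t$.
Elsewhere, (\ref{conormal}) gives
$|e^{ky}\,\Omega^iN(\phi)|\le Ct^\delta e^{-|y|/2}$. The angular
integration is done by Laplace's method: for smooth $F$ and large $s$
with $|\arg s|\le\pi/4$,
\[
 \int e^{-s(1-\omega\cdot\omega')}F(\omega')\,d\omega'
 =\Big(\frac{2\pi}s\Big)^{\sigma}\Big[\sum_{n<J}s^{-n}A_nF(\omega)
 +O(|s|^{-J})\Big]~.
\]
The error involves finitely many derivatives of $F$. The $A_n$ are
polynomials in $\Delta_S$, with $A_0=1$ and
$A_1=\frac12[\Delta_S-\sigma(\sigma-1)]$, as in Hankel's expansion of
the Bessel functions. For $d=1$ there is only $A_0$. With $s=kr$ we
obtain
\[
 H=\Big(\frac{2\pi}k\Big)^{\sigma}\sum_{n<J}k^{-n}A_n
 \Big[e^{kX}\!\int(R+\xi)^{\sigma-n}e^{k\xi}N(U+f)\,d\xi\Big]
 +O(t^{-J-5/4})~,
\]
where the integral runs over $\xi\ge-\sqrt t/4$. For the error we used
$\sigma-\nu\,{\rm Re}\,k\le-\frac32+\frac18$.

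We now insert (\ref{slave}), expand in $f$ and $\xi/R$, and extend the
integrals to the whole line. Every term and every remainder contains at
least two factors from $\cE$, so all integrals converge. Letting the
$A_n$ act produces further monomials. The result is
\begin{equation}\label{local}
 H=C(\ep)\,\cH_J+O(t^{-J-5/4})~,\quad
 \cH_J=R^\sigma e^{kX}\Big[1+\!\!\sum_{1\le{\rm weight}(M)<J}\!\!
 c_M(\ep)\,M\Big]~.
\end{equation}
Here $C(\ep)=(2\pi/k)^\sigma\int e^{k\xi}N(U)\,d\xi$ has $C(0)>0$, and
we take $\ep_0$ so small that it does not vanish. The $c_M$ are
holomorphic and depend only on $g$, $h$ and $d$. The error is
holomorphic in $\ep$. Its angular derivatives obey the same bound, since
rotations commute with the angular integration. The terms of weight one
in the bracket are
\begin{equation}\label{w1}
 c_1(\ep)\,\partial_tX+\frac1R\Big[c_2(\ep)+\frac12\Delta_SX
 +\frac k2|\nabla_SX|^2\Big]~.
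\end{equation}
The explicit form of $c_1$ and $c_2$ will not be needed.

Next, let $I(t)=\int\phi\,e^{k\omega\cdot x}dx$. Since
$1+k^2=2k+\ep^2$, Eq.~(\ref{pde}) implies
$\partial_t[e^{-(1+k^2)t}I]=-e^{-\ep^2t}H$. For $|\arg\ep|<\pi/4$,
(\ref{crude}) gives $|I|\le Ct^{d-1}e^{2t\,{\rm Re}\,k}$, so
$e^{-(1+k^2)t}I\to0$. Hence
\begin{equation}\label{bbd}
 \int_0^\infty e^{-\ep^2t}H\,dt=\int\phi(0,x)\,e^{k\omega\cdot x}\,dx~,
\end{equation}
which is the $d$-dimensional form of the identity of \cite{bbd2}. It
extends to the closed sector because $H=O(t^{-5/4})$.

By (\ref{steep}), the right hand side of (\ref{bbd}) is holomorphic near
$\ep=0$ and smooth in $\omega$. So is the contribution of any bounded
time interval on the left. In the contribution of the error in
(\ref{local}), we can expand $e^{-\ep^2t}$ with a remainder
$O(|\ep^2t|^J)$, which yields a polynomial in $\ep$ plus
$O(|\ep|^{2J})$. Finally we write $\cH_J=\sum_j\ep^jH_j$. Each $H_j$ is
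$R^\sigma e^X$ times a polynomial in $X$ and the monomials, so
$H_j\in S^{-3/2}$ by (\ref{Y}). By Cauchy's estimate, the terms with
$j\ge2J$ add up to $O(|\ep|^{2J}t^{-5/4})$. Dividing by $C(\ep)$, we
arrive at
\begin{equation}\label{central}
 \sum_{j<2J}\ep^j\hat H_j(\ep,\omega)=\Pi_J(\ep,\omega)+O(|\ep|^{2J})~,
\end{equation}
where $\Pi_J$ is a polynomial in $\ep$. The field has disappeared from
this equation, and only the interface is left.

It remains to translate (\ref{central}) back to the time domain. If
$F\in S^{-3/2}$, then $\sqrt t\int_0^1F(tu)(1-u)^{-1/2}du\in S^{-1/2}$,
as one sees by applying $t\partial_t$ and $\Omega$ under the integral.
Hence $\partial_t^{1/2}F\in S^{-3/2}$, and its transform is $\ep\hat F$.
The left hand side of (\ref{memory}) thus lies in $S^{-3/2}$ and has the
transform (\ref{central}). By {\em (a)}, the odd powers of $\ep$ in
$\Pi_J$ are accounted for by terms $b_it^{-3/2-i}$. By {\em (c)}, what
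remains lies in $S^{-J-1}$. This proves (\ref{memory}).

\section{Relaxation to all orders --- existence, recursion and
universality}\label{s3}

\subsection{Half a power of $t$ at a time}

In (\ref{central}) every term but $\hat H_0$ carries at least one factor
$\ep$. Whatever we know about the interface is therefore returned to us
with an error that is smaller by $t^{-1/2}$.

Let us say that a function is {\em expanded to order $n$} if it equals
$\sum_{0\le i<n}t^{-i/2}p_i(\ln t,\omega)$ modulo $S^{-n/2}$, with
polynomials $p_i$. Such an expansion is unique. We show by induction
that $Y$ is expanded to every order, with a leading term free of
logarithms. Order $0$ is (\ref{Y}).

Suppose the statement holds at order $n$, and take $2J\ge n+2$. Then
$e^Y$ and all the $t^{3/2}H_j$ are expanded to order $n$. By {\em (a)}
and {\em (b)}, each $\hat H_j$ is a constant, plus terms
$\ep^i\times$(polynomial in $\ln\ep$) with $1\le i\le n$, plus
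$O(|\ep|^{n+1-\delta})$. Inserting this for $j\ge1$ in (\ref{central}),
we get
\[
 \hat H_0=\mbox{const}+\sum_{i=1}^{n+1}\ep^i\,\tilde p_i(\ln\ep,\omega)
 +O(|\ep|^{n+2-\delta})~.
\]
We subtract from $H_0$ the corresponding terms supplied by {\em (a)},
and apply {\em (c)} to the rest. This shows that $t^{3/2}H_0$ is
expanded to order $n+1$. When $n=0$, no logarithm occurs in
$\tilde p_1$, and so none occurs in the leading term. Now
\[
 t^{3/2}H_0=2^\sigma e^Y\Big(1+\frac X{2t}\Big)^{\sigma}
 \Big[1+\sum c_M(0)M\Big]~.
\]
The last two factors belong to $1+S^{-1}$ and are expanded to order
$n+2$. Hence $e^Y$ is expanded to order $n+1$. Its leading term is
strictly positive, because $Y\ge-L$. We may thus take the logarithm,
which completes the induction.

This proves (\ref{main}) with the $P_0$ of (\ref{P01}). The remainders
lie in the classes $S^{-n/2}$, so the expansion can be differentiated.
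In particular, the shift $a_0(\omega)$ of \cite{rrr} is infinitely
differentiable.

\subsection{The recursion}

Write $\ell=\ln t$ and substitute (\ref{main}) in (\ref{local}). This
gives
\[
 \cH_J\sim2^\sigma e^{ka_0}\,t^{-3/2}e^{\nu\ep\ell}\sum_{n\ge0}t^{-n/2}
 B_n(\ell,\omega,\ep)~,
\]
where $B_n$ does not depend on $J$ once $2J>n$. We have $B_0=1$, and
$B_n-kP_n$ involves only the $P_i$ with $i<n$ and their derivatives.

According to (\ref{central}), all logarithms of $\ep$ must cancel in the
transform. We use {\em (a)} and {\em (b)} order by order in $\ep$, with
$\ell$ now standing for $-2\ln\ep$, and set the $\ell$-derivative of
each coefficient to zero. The common factor
$2^\sigma e^{ka_0}\ep\,\Gamma(1+\partial_\ell)$ is invertible and drops
out. Moving $e^{\nu\ep\ell}$ to the left, we obtain
\begin{equation}\label{rec}
 \sum_{n\ge0}\ep^n\,\gamma_n(\partial_\ell+\nu\ep)\,B_n(\ell,\omega,\ep)=0~,
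\end{equation}
as an identity of formal power series in $\ep$. At order $\ep^n$ it
expresses $\gamma_n(\partial_\ell)P_n$ through earlier terms. For odd
$n$ this determines $P_n$. For even $n$, the simple zero of $\gamma_n$
leaves just the constant term $a_{n/2}(\omega)$ free.

To bound the degrees, let $\cR$ be the ring of formal series in
$u=\ell/t$ and $t^{-1/2}$, with smooth coefficients. These are the
series in which $t^{-n/2}$ multiplies a polynomial of degree at most
$n/2$. If $Y\in\cR$, then $X/t\in\cR$, and a monomial of weight $w$ lies
in $t^{-w}\cR$. Suppose now that $\deg P_i\le i/2$ for $1\le i<n$. It
follows that $\deg B_i\le i/2$ for $i<n$ and $\deg(B_n-kP_n)\le n/2$. By
(\ref{rec}), $\gamma_n(\partial_\ell)B_n$ at $\ep=0$ has degree at most
$\lfloor(n-1)/2\rfloor$. Inverting $\gamma_n(\partial_\ell)$ raises the
degree by one if $n$ is even, and not at all if $n$ is odd. In both
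cases $\deg P_n\le n/2$.

\subsection{The first terms}

From (\ref{gamma}) we have
\begin{align*}
 \gamma_0&=-2\sqrt\pi\,s\,[1+2(1-\ln2)s+\cdots]~,&
 \gamma_1&=\frac1{s-1}~,\\
 \gamma_2&=\frac{4\sqrt\pi}3\,s+\cdots~,&
 \gamma_3&=\frac1{(s-1)(s-2)}~.
\end{align*}
Since $B_1=kP_1$, order $\ep$ of (\ref{rec}) gives
$P_1=-2\sqrt\pi\,\nu$, as in (\ref{P01}). Let $\doteq$ denote equality
up to terms that depend only on $g,h,d$ and $\ep$. With $P_1$ constant,
(\ref{local}) and (\ref{w1}) give
\[
 B_2\doteq kP_2+\tfrac14\big(2\sigma P_0+\Delta_SP_0+k|\nabla_SP_0|^2\big)~,
 \qquad B_3\doteq kP_3+kP_1B_2~.
\]
Order $\ep^2$ then reads, with $\mu_d=\partial_\ell P_2$,
\[
 -4\sqrt\pi\,(1-\ln2)\,\nu^2+(1-\nu)P_1
 +\frac{4\sqrt\pi}3\Big(\mu_d-\frac{\sigma\nu}2\Big)=0~,
\]
and its solution is (\ref{P2}). For $d=1$ we recover the value
$\frac98(5-6\ln2)$ of \cite{bbd1,bbd2,graham}. Order $\ep^3$ gives
$\frac{4\sqrt\pi}3\nu B_2+\frac12B_3\doteq0$ at $\ep=0$. Hence
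$P_3\doteq\frac13P_1B_2$, which is (\ref{P3}).\footnote{The symmetries
of (\ref{pde}) provide a check. Replacing $t$ by $t+t'$ adds $2t'$ to
$a_0$ and $-\nu t'$ to $a_1$, and (\ref{P3}) then changes by
$-P_1t'/2$, as it should. Centering a spherical front at $x_0$ adds
$x_0\cdot\omega$ to $a_0$ and $-[x_0^2-(x_0\cdot\omega)^2]/4$ to $a_1$,
and correctly leaves (\ref{P3}) unchanged.}

\subsection{The leading logarithms}

Let $\bar B_n(\ep)$ be the coefficient of $\ell^{\lfloor n/2\rfloor}$ in
$B_n$. It is found by computing modulo $t^{-1}\cR$, where all monomials
of positive weight drop out:
\begin{equation}\label{top}
 \sum_{n\ge0}t^{-n/2}B_n\equiv\Big(1-\frac{\nu u}2\Big)^{\sigma}
 \exp\Big(k\sum_{n\ge1}t^{-n/2}P_n\Big)~.
\end{equation}
The coefficient of $\ell^j$ in (\ref{rec}) gives, for every $j\ge0$,
\begin{equation}\label{toprec}
 \gamma_{2j}(\nu\ep)\bar B_{2j}+\ep\,\gamma_{2j+1}(\nu\ep)\bar B_{2j+1}
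 +\ep^2(j+1)\gamma_{2j+2}'(0)\,\bar B_{2j+2}=O(\ep^3)~.
\end{equation}
Its orders $\ep$ and $\ep^2$ fix the leading coefficients of $P_{2j+1}$
and $P_{2j+2}$ in turn. Neither $g$, $h$ nor the $a_i$ appear in
(\ref{top}) and (\ref{toprec}), so these coefficients are universal.

For $d=1$ it thus suffices to check that (\ref{LL}) solves
(\ref{toprec}). Put $c=2\mu_1/3$ and $s=3\ep/2$, and let
$(a)_j=a(a+1)\cdots(a+j-1)$. Inserting (\ref{LL}) in (\ref{top}) gives
\[
 \bar B_{2j}=\frac{c^j}{j!}\,(\tfrac32-s)_j~,\qquad
 \bar B_{2j+1}=kP_1\frac{c^j}{j!}\,(2-s)_j~,
\]
while the functional equation of $\Gamma$ gives
\[
 \gamma_{2j}(s)=\frac{(-1)^j\gamma_0(s)}{(\frac32-s)_j}~,\qquad
 \gamma_{2j+1}(s)=\frac{(-1)^j\gamma_1(s)}{(2-s)_j}~.
\]
So, up to $O(\ep^3)$, Eq.~(\ref{toprec}) is $(-c)^j/j!$ times the same
equation for $j=0$, which we solved above. This proves (\ref{LL}).

The shape of the front now follows by inserting (\ref{main}) in
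(\ref{slave}). As a monomial of weight $w$ lies in $t^{-w}\cR$, we get
\[
 \phi\big(t,(R+\xi)\omega\big)\sim U(\xi)-\frac3{2t}U_1(\xi)
 +\sum_{n\ge3}t^{-n/2}Q_n(\ln t,\omega,\xi)~,
\]
uniformly for $\xi$ bounded below, with $\deg Q_n\le n/2-1$. Only the
term of weight one contributes to the highest possible power of $\ln t$,
whose coefficient is therefore a universal multiple of $U_1$. For $d=1$,
this and (\ref{main}) are the expansions, the degree bounds and the
universality predicted in \cite{graham}.

\subsection{Velocity and curvature}

Differentiating (\ref{main}), we find that in every direction and at
every level the radial velocity is
\[
 v_h=2-\frac{d+2}{2t}\Big(1-\sqrt{\frac\pi t}\,\Big)
 -\mu_d\,\frac{\ln t}{t^2}+O\Big(\frac1{t^2}\Big)~.
\]
This contains (\ref{old}) as a statement about the velocity itself. The
normal velocity $v_n$ differs from $v_h$ by $O(t^{-2})$, and the
curvature of the interface is $\kappa=(d-1)/2t+O(t^{-2}\ln t)$. Hence
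\[
 v_n=2-\Big(\frac3{2t}+\kappa\Big)\Big(1-\sqrt{\frac\pi t}\,\Big)
 +O\Big(\frac{\ln t}{t^2}\Big)~.
\]
One might have hoped to rescue a local description by subtracting
$\kappa$ from the time dependent planar velocity (\ref{old}). For
$d\ge2$ this fails at order $t^{-3/2}$: the response to curvature itself
depends on the age of the front, as a result of the memory in
(\ref{memory}).

Let us finally state the limits of these results. The expansions are
asymptotic. We do not claim that they converge, or that the $a_j$ can be
prescribed independently. Our proof rests on the maximum principle and
on $g'\le g'(0)$. It therefore does not cover all pulled fronts, nor the
higher order equations treated formally in \cite{evs}, for which the
logarithmic delay has been proved in \cite{as}. Moreover,
(\ref{memory}) describes the late stage of a front that grows from a
seed in a uniform medium. Whether a similar equation holds when the
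front is coupled to an outer field, as in a streamer, remains to be
seen.

\end{document}
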